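\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ft}{\mathfrak t}
\newcommand{\Jb}{\overline J}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Alt}{\operatorname{Alt}}
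\newcommand{\ev}{\mathrm{ev}}
\newcommand{\odd}{\mathrm{odd}}

\title{Odd homology of Jacobian factors in any ranks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We disprove the homological part of the Cherednik--Philipp conjecture
on modules over plane curve singularities. For some unibranch
singularities with three characteristic pairs, the varieties of
standard modules have odd Borel--Moore homology in every rank. From
rank three on, two pairs suffice. In rank one we obtain Jacobian
factors whose total odd Betti number exceeds any given multiple of the
Euler characteristic. They have no affine paving, and they give
elliptic affine Springer fibers for $GL_{216}$ that are not pure. The
proof compares equivariant homology with sections of line bundles on
nested Hilbert schemes of the plane.
\end{abstract}

\maketitle
\tableofcontents

\setcounter{section}{-1}
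\section{\sc Introduction}

Cherednik and Philipp \cite{ChP2} attach two geometric
superpolynomials to a unibranch plane curve singularity and a rank
$r$. One counts modules over finite fields, and the other records the
Betti numbers of the varieties of these modules. They decompose the
varieties into affine cells for torus knots. For all singularities,
they conjecture that the odd homology vanishes and that the two
polynomials agree. We disprove this in every rank. The key is to work
in rank three, where a torus acts, even when the goal is a statement
in rank one.

\subsection{\bf Jacobian factors}
Let $\cO=\C[[z]]$. A \emph{branch} is a subring
$R=\C[[\xi,\eta]]\subset\cO$ of finite codimension $\delta$. An
$R$-submodule $M\subset\cO^r$ is \emph{standard} if $\cO M=\cO^r$.
Its \emph{deviation} is $r\delta-\dim\cO^r/M$. The standard modules of
deviation $e$ form a quasi-projective variety $\cJ_{R,r}[e]$. This is
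the part $\ell=0$ of the flagged Jacobian factor of \cite{ChP2}.

The \emph{Jacobian factor} $\Jb_R$ is the projective variety of
$R$-submodules of $\cO$ of a fixed colength $d\ge\delta$. It does not
depend on $d$, and it is stratified by the $\cJ_{R,1}[e]$; see
\cite{PS}. It is also a connected component of the affine Springer
fiber of the operator $\eta$ on the $\C((\xi))$-vector space $\C((z))$.

Homology will always be Borel--Moore homology with complex
coefficients. We write $h_\ev$ and $h_\odd$ for the sums of the even
and of the odd Betti numbers, and $\chi=h_\ev-h_\odd$.

\subsection{\bf Main Theorem}
Part (i) of the Main Conjecture of \cite{ChP2} includes the assertion
that $h_\odd(\cJ_{R,r}[e])=0$ for all $R,r,e$. For $k\ge12$ put
\[
\xi_k=z^{72}+z^{6k+1},\qquad \theta_k=\xi_k^{\,k}z^6,\qquad
R_k=\C[[\xi_k,\theta_k]].
\]
This branch has Puiseux characteristic $(72;\,72k+6,\,78k-65)$.
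Setting $z=\zeta^3$, we also define, for $K\ge78k$ and $\tau\ne0$,
\[
S_{k,K,\tau}=\C[[\xi_k,\ \theta_k+\tau\zeta^{3K+1}]]\subset\C[[\zeta]].
\]
Its characteristic is $(216;\,216k+18,\,234k-195,\,3K+1)$.

\begin{maintheorem}\label{main}
There is a constant $C$ such that the following holds for all
sufficiently large $k$.

(i) For every $r\ge3$, one of the varieties $\cJ_{R_k,r}[e]$ has
nonzero odd homology.

(ii) There is an integer $K$ with $78k\le K\le Ck$ such that, for all
but finitely many $\tau\in\Z$, the branch $S=S_{k,K,\tau}$ satisfies
\[
h_\odd(\Jb_S)\ \ge\ k^{216}/C,\qquad \chi(\Jb_S)\ \le\ Ck^{215}.
\]
For every $r\ge1$, one of the varieties $\cJ_{S,r}[e]$ has nonzero
odd homology.
\end{maintheorem}

\begin{corollary}\label{cor}
For $S$ as in (ii), the variety $\Jb_S$ has no affine paving and its
cohomology is not pure. The singular and motivic superpolynomials of
$S$ are different in every rank.
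\end{corollary}

One characteristic pair never gives odd homology, by \cite{ChP2}. So
the number of pairs in (i) is the smallest possible.

The idea is as follows. We map the equivariant homology of the
varieties of submodules of $\cO^3$ to a polynomial ring. The image is
trapped between spaces of sections of two nearby line bundles on a
variety $\cW$ of nested ideals of $\C[x,y]$. This variety maps to the
Lie algebra of the torus. As $k\to\infty$, the Euler characteristic
grows no faster than the sections on a general fiber. The even Betti
numbers grow at least as fast as the sections on the fiber over $0$.
The general fiber has dimension $216$, and we show that the special
one has dimension at least $217$.

\subsection{\bf Connections and applications}
Affine cell decompositions of $\Jb_R$ were found by Piontkowski
\cite{Pi} for torus knots and for several families with two pairs, and
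by Gorsky, Mazin and Oblomkov \cite{GMO} for generic curves. See
\cite{ChP2,HJO} for torus knots in any ranks. The conjectures of
\cite{ChD,ChP1} on the Betti numbers of $\Jb_R$ include the vanishing
of the odd ones, so they fail too.

The motivic side is in good shape. Kivinen and Tsai \cite{KT} computed
the number of points of $\Jb_R$ for every branch. Oblomkov
\cite{Ob1,Ob2} recently proved polynomiality in all ranks and
expressed the motivic superpolynomial through elliptic Hall operators.
These results concern point counts and classes in the Grothendieck
ring. By Theorem \ref{main}, such formulas do not in general give
Betti numbers.

Goresky, Kottwitz and MacPherson introduced the purity hypothesis for
affine Springer fibers in \cite{GKM1} and proved it for equivalued
elements in \cite{GKM2}. See \cite{Che} for a recent discussion.
Corollary \ref{cor} shows that it fails for ramified elliptic elements
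in type $A$.

Several of our tools come from earlier work. Viewing homology classes
of the affine Grassmannian as functions is classical; see \cite{BFM}.
The passage from affine Springer fibers to sheaves on Hilbert schemes
is due to Gorsky, Kivinen and Oblomkov \cite{GKO}, and
Section~\ref{sec:lower} is an elementary version of their action,
based on \cite{Lu}. The stratification by saturation and the
surjectivity argument in Section~\ref{sec:upper} are special cases of
constructions in \cite{Ob2}, where earlier work of Tsai is credited;
compare \cite{GKM2}. The pole estimate there is in the spirit of
\cite{GKM1,Tu}. Excess dimension of flag Hilbert schemes was observed
in \cite{GNR}. What we add is the two-sided estimate of Theorem
\ref{sandwich}, the excess fiber of Theorem \ref{excess}, and the
resulting bound for Betti numbers.

\section{\sc Homology and Hilbert schemes}

\subsection{\bf Lowest weights}
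For a variety $X$, the weights of $H_j(X)$ are at least $-j$. Put
\[
W(X)=\bigoplus_i W_{-2i}H_{2i}(X)\subset H_\ev(X).
\]
These groups behave like Chow groups; cf.\ \cite{To}. They admit
proper push-forwards, smooth pull-backs and Chern classes. A section
$s$ of a vector bundle gives a Gysin map $s^!$ to the group $W$ of its
zero locus. Pull-back along a torsor under a vector bundle is an
isomorphism. For closed $Y\subset X$, strictness of the weight
filtration gives an exact sequence
\begin{equation}\label{rightexact}
W(Y)\to W(X)\to W(X\setminus Y)\to0 .
\end{equation}

Let $T=(\C^*)^3$, $H=H^*_T(pt)=\C[t_1,t_2,t_3]$ and
$\ft=(t_1,t_2,t_3)$. The equivariant groups $W^T(X)$ are defined using
the varieties $X\times^T(\C^m\setminus0)^3$ for large $m$, and they
have the same properties. Applying \eqref{rightexact} to the zero
sections of the three tautological line bundles, we get
\begin{equation}\label{forget}
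W(X)=W^T(X)/\ft\,W^T(X).
\end{equation}
We also use the localization theorem in equivariant homology; see
\cite{Bri}.

\subsection{\bf Euler characteristics}
We need the following result from \cite[Section 1.1]{KT}. For coprime
$a,b$, define a ring endomorphism of the symmetric functions by
$\varphi_{a/b}(e_l)=\sum_\pi e_\pi$. Here $\pi$ runs over the Dyck
paths with $la$ horizontal and $lb$ vertical steps, and $e_\pi$ is the
product of the $e_j$ over the lengths $j$ of the vertical runs of
$\pi$.

Let $R$ be a branch over $\Z$ with Newton pairs
$(b_1,a_1),\dots,(b_g,a_g)$, so that $b_1\cdots b_g$ is its
multiplicity. The result is that the number of points of $\Jb_R$ over
finite fields of large characteristic is a polynomial in the size of
the field. Its value at $1$, which is $\chi(\Jb_R)$, is the sum of the
coefficients of $\varphi_{a_1/b_1}\cdots\varphi_{a_g/b_g}(e_1)$ in the
basis $\{e_\mu\}$.

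\begin{lemma}\label{euler}
If $R$ has multiplicity $n$ and its characteristic exponents are at
most $B$, then $\chi(\Jb_R)\le C_nB^{n-1}$, where $C_n$ depends only
on $n$.
\end{lemma}
\begin{proof}
All $a_i$ are at most $B$. A path with $j$ vertical runs is determined
by their lengths and by the positions of all but the first. So there
are $O(B^{j-1})$ such paths. Hence the coefficient of $e_\mu$ in
$\varphi_{a_i/b_i}(e_\lambda)$ is $O(B^{\,l(\mu)-l(\lambda)})$, where
$l$ is the number of parts. The coefficient of $e_\mu$ in the final
function is therefore $O(B^{\,l(\mu)-1})$, and $l(\mu)\le n$.
\end{proof}

\subsection{\bf Hilbert schemes}\label{sec:hilb}
Throughout the paper, $b(y)=b_0+b_1y+\dots+b_{215}y^{215}$ is a
polynomial with indeterminate coefficients. Fix $N\le216$, and let
$\Hilb^N$ be the Hilbert scheme of ideals $I\subset\C[x,y]$ of
colength $N$. It is smooth and irreducible, and the non-reduced
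subschemes form an irreducible divisor \cite{Fo}.

The line bundle $\mathcal L=\det(\C[x,y]/I)$ has the section
$\sigma=1\wedge y\wedge\dots\wedge y^{N-1}$. The locus $\sigma\ne0$
consists of the ideals
\[
\Bigl(\ \prod_{i=1}^N(y-w_i),\ \ x-b(y)\Bigr).
\]
Thus the regular functions on this locus are the elements of
$\mathcal B=\C[w]^{S_N}[b_0,\dots,b_{215}]$ that depend only on the
remainder of $b$ modulo $\prod(y-w_i)$.

Let $\Delta$ be the Vandermonde determinant of $w_1,\dots,w_N$, and
put $\Alt h=\Delta^{-1}\sum_{v\in S_N}\operatorname{sgn}(v)\,v(h)$.
We define two kinds of subspaces of $\mathcal B$:
\begin{itemize}
\item $U$ is spanned by the elements $\Alt\prod_i g_i(b(w_i),w_i)$,
where $g_1,\dots,g_N$ are monomials in $x,y$ of degree at most $N$;
\item $V_j$ consists of the $u\in\mathcal B$ such that $\Delta^ju$ is
a polynomial in the $w_i$ and the $b(w_i)$.
\end{itemize}

\begin{lemma}\label{sections}
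(a) The elements of $\sigma U$ extend to sections of $\mathcal L$.
They generate $\mathcal L$ and separate the points of $\Hilb^N$.

(b) The elements of $\sigma^jV_j$ extend to sections of $\mathcal L^j$.
\end{lemma}
\begin{proof}
The sections in (a) are the $g_1\wedge\dots\wedge g_N$. They are the
Pl\"ucker coordinates of the space of elements of $I$ of degree at
most $N$. This space has codimension $N$ and generates $I$, which
gives (a).

On the \'etale cover of the reduced locus by ordered configurations,
$\mathcal L$ has a trivialization in which $\sigma=\Delta$. So
$\sigma^ju$ is regular on the reduced locus, as well as where
$\sigma\ne0$. The rest of $\Hilb^N$ has codimension at least two,
since $\sigma$ does not vanish identically on the non-reduced divisor.
\end{proof}

\section{\sc Modules of rank three}

\subsection{\bf Main claims}

\subsubsection{\sf Basic definitions}
Let $\Lambda=\cO^3$, with the coordinate action of $T$. For a branch
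$R$, let $Q_d(R)$ be the projective variety of all $R$-submodules
$M\subset\Lambda$ of colength $d$.

For an equivariant vector bundle $E$, let $b(E)=\prod b(w)$, where $w$
runs over the Chern roots of $E$. This class is multiplicative in
exact sequences. Put $\cA=H[b_0,\dots,b_{215}]$ and define
\[
\Phi:W^T(Q_d(R))\to\cA,\qquad \Phi(\alpha)=\int_\alpha b(\Lambda/M).
\]
The image $\cM_d(R)$ of $\Phi$ is an $H$-module of forms of degree $d$
in the $b_i$. Let $\cM(R)=\bigoplus_d\cM_d(R)$.

Put $P(y)=(y-t_1)(y-t_2)(y-t_3)$. Suppose that $\xi\in R$ has order
$n$, and let $N=3n$. The bundles $M/\xi M$ and $\Lambda/\xi\Lambda$
have the same class in equivariant $K$-theory, because
$\xi\Lambda/\xi M\cong\Lambda/M$. Hence the Chern roots
$w_1,\dots,w_N$ of $M/\xi M$ satisfy
\begin{equation}\label{roots}
\prod_{i=1}^N(y-w_i)=P(y)^n .
\end{equation}
For $n\le72$, let $U_n$ and $V_{n,j}$ be the images in $\cA$ of the
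spaces $U$ and $V_j$ under the substitution \eqref{roots}. A product
of subspaces of $\cA$ will mean the span of all products of their
elements.

\subsubsection{\sf The two inclusions}

\begin{theorem}\label{sandwich}
Let $R'=\C[[\xi,\eta]]$ be a branch, where $\xi$ has order $n\le72$,
and let $R=\C[[\xi,\xi^k\eta]]$ with $k\ge1$. Then
\[
U_n^{\,k}\,\cM(R')\ \subset\ \cM(R)\ \subset\ V_{n,k+2}\,\cM(R').
\]
\end{theorem}

Let $c_0+c_1y+c_2y^2$ be the remainder of $b$ modulo $P$.

\begin{corollary}\label{trap}
For $k\ge12$ we have
\[
(U_1U_6U_{72})^k\ \subset\ \cM(R_k)\ \subset\
H[c_0,c_1,c_2]\,V_{6,k+2}\,V_{72,k+2}.
\]
\end{corollary}
\begin{proof}
We have $1\in\cM(\cO)$. Theorem \ref{sandwich} for $(\xi,\eta)=(z,0)$
then gives $U_1^k\subset\cM(\cO)$.

The $T$-fixed points of $Q_d(\cO)$ are the modules
$\bigoplus z^{\mu_i}\cO$, where $b(\Lambda/M)$ restricts to
$\prod b(t_i)^{\mu_i}$. By localization, the elements of $\cM(\cO)$
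depend only on $b$ modulo $P$. So $\cM(\cO)\subset H[c_0,c_1,c_2]$.

Now apply Theorem \ref{sandwich} to $(z^6,z)$ and then to
$(\xi_k,z^6)$. This is possible since
$\C[[z^6,z^{6k+1}]]=\C[[\xi_k,z^6]]$.
\end{proof}

\subsection{\bf Proof of the first inclusion}\label{sec:lower}
By induction we may take $k=1$. Let $\mathcal F$ be the union of the
projective varieties of chains of $R$-modules
\[
\Lambda\supset L_0\supset L_1\supset\dots\supset L_N=\xi L_0,
\qquad \dim L_{i-1}/L_i=1 .
\]
Put $w_i=c_1(L_{i-1}/L_i)$. A class $\gamma\in W^T(\mathcal F)$
defines the functional
\[
\Psi_\gamma(h)=\int_\gamma b(\Lambda/L_0)\,h
\qquad\text{on } \C[w_1,\dots,w_N,b_0,\dots,b_{215}].
\]
Pushing $\gamma$ forward shows that $\Psi_\gamma(1)\in\cM(R)$. The
vector space of these functionals is stable under composition with the
following three operators.

(a) Multiplication by $w_i$. This is clear.

(b) The transposition $s_i$ of $w_i$ and $w_{i+1}$. Let
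$\mathcal F^i$ be the variety of chains with $L_i$ omitted. Let
$p:\mathcal F'\to\mathcal F^i$ be the $\mathbb P^1$-bundle of all
subspaces $L_i$ that can be inserted. Then $\mathcal F\subset\mathcal
F'$ is the zero locus of the section $s$ of
$\operatorname{Hom}(L_i/L_{i+1},L_{i-1}/L_i)$ given by $\xi\eta$. The
Chern class of this line bundle is $w_i-w_{i+1}$, and
$p_*((w_i-w_{i+1})h)=\pm(h+s_ih)$. So the class $s^!p^*p_*\gamma$ has
the functional $h\mapsto\pm\Psi_\gamma(h+s_ih)$.

(c) The operator $h\mapsto b(w_1)\,h(w_2,\dots,w_N,w_1)$. It comes
from the push-forward along the map that sends a chain to
$L_1\supset\dots\supset L_N\supset\xi L_1$.

By (b) and (c), the space is also stable under multiplication by every
$b(w_i)$.

If $L$ is an $R'$-module, then $\xi\eta L\subset\xi L$. So every
complete flag in $L/\xi L$ gives a point of $\mathcal F$. Pull a class
$\alpha\in W^T(Q_d(R'))$ back to the bundle of these flags. By
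\eqref{roots}, the resulting functional is
$h\mapsto\pm\Phi(\alpha)\Alt h$, with the substitution \eqref{roots}
made in $\Alt h$. Composing it with multiplication by
$\prod g_i(b(w_i),w_i)$ and evaluating at $1$, we get
$U_n\Phi(\alpha)\subset\cM(R)$. \qed

\subsection{\bf Proof of the second inclusion}\label{sec:upper}

\subsubsection{\sf The strata}
Fix $d$. For $M\in Q_d(R)$ put $L=R'M$. Let $\lambda_1,\dots,\lambda_N$
be the exponents of the elementary divisors of $M\subset L$ over
$\C[[\xi]]$, and let $Y_\lambda\subset Q_d(R)$ be the set of modules
with a given $\lambda$. We order the partitions $\lambda$ totally,
first by $|\lambda|$ and then by a refinement of the dominance order.

Let $F_j$ be the image of $L\cap\xi^{-j}M$ in $\bar L=L/\xi L$. This
is an increasing filtration, and
\begin{equation}\label{filtration}
\dim F_j=\#\{i:\lambda_i\le j\},\qquad \eta F_j\subset F_{j+k}.
\end{equation}
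In particular $F_j=0$ for $j<0$. Moreover, $F_0$ generates $\bar L$
over $\C[\eta]$.

Let $B$ be the projective variety of pairs $(L,F)$, where
$L\in Q_{d-|\lambda|}(R')$ and $F$ satisfies \eqref{filtration}. Let
$B^\circ\subset B$ be the open subset where $F_0$ generates $\bar L$.

Consider the model $L=\C[[\xi]]^N$ with the filtration $F$ defined by
the sublattice $\bigoplus\xi^{\lambda_i}\C[[\xi]]$. All endomorphisms
of $L$ are taken modulo $\xi^{d+1}$. Let $\Pi$ be the group of
automorphisms of $L$ that preserve $F$. Let $G_p\subset\Pi$ be the
subgroup of elements congruent to $1$ modulo $\xi^p$. The sublattices
$M\subset L$ with filtration $F$ form a single $G_1$-orbit $\Omega$.
For $M\in\Omega$ put
\[
E_M=\{A\in\End L:\xi^kAM\subset M\}\ \subset\
E=\{A\in\End L: AF_j\subset F_{j+k}\ \forall j\}.
\]
The spaces $E/E_M$ form a $\Pi$-equivariant vector bundle on $\Omega$.

Take the closure of $\{(M,E_M)\}$ in a product of two Grassmannians,
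and let $\overline\Omega\supset\Omega$ be its equivariant resolution.
Then $E/E_M$ extends to a quotient bundle $\cQ$ of $E$ on
$\overline\Omega$. Every point of $\overline\Omega$ gives a sublattice
$M$. By continuity, if $A\in E$ vanishes in $\cQ$ at that point, then
$\xi^kAM\subset M$. For points outside $\Omega$, the type of
$M\subset L$ is strictly smaller than $\lambda$.

Twisting by the principal $\Pi$-bundle of frames of $(L,F)$, we obtain
a smooth projective morphism $\pi:X\to B$ with fiber
$\overline\Omega$. The operator $\eta$ defines a $T$-invariant section
$s$ of $\cQ$ on $X$. Its zero locus $Z$ maps to $Q_d(R)$.

Let $Z^\circ\subset Z$ be the open part that lies over $B^\circ$ and
in $\Omega$. By Nakayama's lemma, $Z^\circ$ maps bijectively onto
$Y_\lambda$. At a point of $Z\setminus Z^\circ$, either $R'M\ne L$, or
the type of $M\subset L$ is smaller than $\lambda$. In both cases
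$M\in Y_\mu$ with $\mu<\lambda$. By induction,
$\bigcup_{\mu\le\lambda}Y_\mu$ is closed. The map
$Z^\circ\to Y_\lambda$ is proper and bijective, hence a homeomorphism.

\begin{lemma}\label{tower}
The map $Z^\circ\to B^\circ$ is a composition of torsors under vector
bundles. Along $Z^\circ$, the section $s$ is transversal to the zero
section in each fiber of $\pi$.
\end{lemma}
\begin{proof}
Put $\fg=\End\bar L$ and
$\fg_m=\{A\in\fg:AF_j\subset F_{j+m}\ \forall j\}$. Let
$\Omega_p=G_p\backslash\Omega$. Then $\Omega_1$ is a point, and
$\Omega_{p+1}\to\Omega_p$ is a torsor under $\fg/\fg_p$.

Define $Z_p\subset\Omega_p$ by the condition
$\eta\in E_M+\xi^p\End L$. For $p=1$ it holds by \eqref{filtration},
and for large $p$ it is the equation $s=0$. Over $Z_p$, the
obstruction to the next condition is the class of $\eta$ in
\[
(E_M+\xi^p\End L)/(E_M+\xi^{p+1}\End L)=\fg/\fg_{p+k}.
\]
Replacing $M$ by $(1+\xi^pA)M$ adds $[\eta,A]$ to this class. So
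$Z_{p+1}\to Z_p$ is given by affine-linear equations with linear part
\[
\operatorname{ad}\eta:\ \fg/\fg_p\to\fg/\fg_{p+k}.
\]

It remains to show that this map is surjective over $B^\circ$. Under
the trace form, the dual of its cokernel consists of the
$A\in\fg_{-p-k-1}$ that commute with $\eta$. Such an $A$ kills $F_0$.
Since $F_0$ generates $\bar L$, we get $A=0$.
\end{proof}

By the lemma, $s^!\pi^*\alpha$ restricts on $Z^\circ$ to the pull-back
of $\alpha|_{B^\circ}$. As $\alpha$ runs over $W^T(B)$, these
restrictions exhaust $W^T(Y_\lambda)$. So, by \eqref{rightexact},
\emph{the group $W^T(Q_d(R))$ is spanned by the push-forwards of the
classes $s^!\pi^*\alpha$, for all $\lambda$ and $\alpha$.}

The value of $\Phi$ on such a class is
\begin{equation}\label{value}
\int_\alpha b(\Lambda/L)\,u(w),\qquad\text{where}\quad
u(w)=\int_{\overline\Omega}b(L/M)\,c_{\rm top}(\cQ).
\end{equation}
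The polynomial $u\in\C[w,b_0,\dots,b_{215}]$ is computed in the model,
equivariantly for the diagonal torus $D\subset GL_N$. In the first
integral, the $w_i$ are the Chern roots of the bundles $F_j/F_{j-1}$.

\subsubsection{\sf Poles}

\begin{lemma}\label{poles}
The product $\Delta^{k+1}u$ is a polynomial in the $w_i$ and the
$b(w_i)$.
\end{lemma}
\begin{proof}
Choose distinct $a_1,\dots,a_N\in\C$. The element
$A=\xi\operatorname{diag}(a_1,\dots,a_N)$ of $E$ defines a
$D$-invariant section of $\cQ$. Hence $u$ is the integral of $b(L/M)$
over a $D$-equivariant homology class of the projective variety
\[
\Gamma=\{M\subset L:\ \xi^kAM\subset M,\ \dim L/M=|\lambda|\}.
\]
The fixed points of $\Gamma$ are the lattices
$\bigoplus\xi^{\mu_i}\C[[\xi]]$. So localization gives
\[
u=\sum_\mu r_\mu(w)\prod_i b(w_i)^{\mu_i}
\]
with rational functions $r_\mu$. The only subtori of codimension one
with further fixed points are the tori $D'=\ker(w_i-w_j)$. Thus all
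poles of the $r_\mu$ lie on the hyperplanes $w_i=w_j$.

A lattice fixed by $D'$ is a sum of coordinate lattices of rank one
and a lattice
$\langle\xi^{\mu_i}e_i+\phi e_j,\ \xi^{\mu_j}e_j\rangle$, where
$\phi\in\C[[\xi]]/(\xi^{\mu_j})$. It lies in $\Gamma$ only if
$\xi^{k+1}\phi=0$. Hence $\dim\Gamma^{D'}\le k+1$.

After we invert the polynomials prime to $w_i-w_j$, our class comes
from $\Gamma^{D'}$. The equivariant homology of $\Gamma^{D'}$ is
generated over $\C[w]$ by homogeneous $D/D'$-equivariant classes. Such
a class of degree $2m$ localizes to multiples of $(w_i-w_j)^{-m}$ at
the fixed points, and $m\le k+1$. (Classes of odd degree localize to
zero.) So the order of the pole is at most $k+1$.
\end{proof}

\subsubsection{\sf Conclusion}
The ring $\C[w]$ is free over $\C[w]^{S_N}$, and the pairing
$\Alt(hh')$ on it is perfect. Choose dual bases $\{h_i\}$ and
$\{h_i^\vee\}$. Then $u=\sum_ih_iu_i$, where $u_i=\Alt(h_i^\vee u)$.
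By Lemma \ref{poles}, $u_i\in V_{k+2}$.

Write $\alpha$ as the push-forward of a class $\tilde\alpha$ on the
bundle of complete flags refining $F$. By \eqref{roots}, the value
\eqref{value} equals
\[
\sum_i u_i\int_{\tilde\alpha}b(\Lambda/L)\,h_i(w),
\]
where now $u_i\in V_{n,k+2}$. Pushing $h_i\cap\tilde\alpha$ forward to
$Q_{d-|\lambda|}(R')$, we see that each integral lies in $\cM(R')$.
This completes the proof of Theorem \ref{sandwich}. \qed

\section{\sc The special fiber}

\subsection{\bf Main claim}
For $n=1,6,72$, put $I_n=(P(y)^n,\ x-b(y))$. The map
$(t,b)\mapsto(t,I_1,I_6,I_{72})$ is an embedding
\[
\operatorname{Spec}\cA\ \to\
\mathbb A^3\times\Hilb^3\times\Hilb^{18}\times\Hilb^{216}.
\]
Let $\cW$ be the closure of its image. The general fiber of
$\cW\to\mathbb A^3$ has dimension $216$.

\begin{theorem}\label{excess}
The fiber of $\cW$ over $t=0$ contains an irreducible subvariety
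$\Sigma$ of dimension at least $217$. At its general point,
$I_1=(y^3,\ x-c_0-c_1y-c_2y^2)$ with $c_0\ne0$.
\end{theorem}

\subsection{\bf Proof of Theorem \ref{excess}}
The three-dimensional group of substitutions
$x\mapsto x-c_0-c_1y-c_2y^2$ preserves $\cW$. It therefore suffices to
prove that the set
\[
\Sigma_0=\{(J,I):\ (0,\,(x,y^3),\,J,\,I)\in\cW\}
\]
has dimension at least $214$. We will obtain its points from divisors
on plane curves that are linearly equivalent to multiples of a single
point.

\subsubsection{\sf An irreducible family}
Let $\fm=(x,y)\subset\C[[x,y]]$. Fix polynomials $p,q$ that generate
$\fm$ and satisfy $\partial_yq(0)\ne0$. Let $G$ be the
$18$-dimensional affine space of polynomials
\[
g=y^3+\sum_{i<6,\ j<3}g_{ij}x^iy^j .
\]
Let $G_0\subset G$ be the $15$-dimensional subspace where
$g(0,y)=y^3$. For $g\in G$ and $\epsilon\in\C$ put
\[
f=qg+(x+\epsilon)^6p .
\]

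The variety of ideals $\fa\subset\C[[x,y]]$ of colength $12$ is
irreducible of dimension $11$ \cite{Br}. Let $\cZ$ be its open subset
where the monomials $x^iy^j$ with $i<6$ and $j<3$ span
$\C[[x,y]]/\fa$. Define
\[
\cX=\{(g,\epsilon,\fa)\in G\times\C\times\cZ:\ f\in\fa\}.
\]

\begin{lemma}\label{irreducible}
The locus $\epsilon\ne0$ is dense in $\cX$. The projection identifies
it with an open subset of $G\times\C^*$.
\end{lemma}
\begin{proof}
For $\epsilon\ne0$, the linear part of $f$ is nonzero. So
$\fa=(f)+\fm^{12}$, which gives the second claim.

The variety $\cX$ is the zero locus of a section of the bundle
$\fm/\fa$ of rank $11$. So all its components have dimension at least
$18+1+11-11=19$. We show that the locus $\epsilon=0$ has dimension at
most $18$.

Suppose that $\dim\C[[x,y]]/(\fa,q)=e$. Such ideals form a set of
dimension at most $12-e$; cf.\ \cite{ES}. Indeed, they correspond to
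free $GL_{12}$-orbits of triples consisting of two commuting nilpotent
matrices $q,p$ and a cyclic vector. The matrix $q$ has $e$ Jordan
blocks, so the nilpotent elements have codimension $e$ in its
centralizer. This gives the bound $(144-e)+12-144$.

For a fixed $\fa\in\cZ$, the condition $qg+x^6p\in\fa$ is an
affine-linear system of rank $12-e$ on $g$. Its solutions have
dimension at most $18-(12-e)$. The total is at most $18$.
\end{proof}

\subsubsection{\sf Limits}

\begin{lemma}\label{limit}
Let $(g,0,\fa)\in\cX$ with $g\in G_0$. Put $J=(x^6,g)$ and
$f=qg+x^6p$. There is an ideal $I$, supported at the origin, such that
$(J,I)\in\Sigma_0$, $f\in I\subset J$, and
\begin{equation}\label{link}
q^{12}I=x^{72}\fa\qquad\text{in }\ \C[[x,y]]/(f).
\end{equation}
\end{lemma}
\begin{proof}
First take a general point $(g,\epsilon,\fa)$ of $\cX$. By Lemma
\ref{irreducible}, $(g,\epsilon)$ is general in $G\times\C^*$. So
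$P(y)=g(-\epsilon,y)$ has simple roots $t_1,t_2,t_3$, and neither $q$
nor $\partial_xg$ vanishes at the points $A_i=(-\epsilon,t_i)$.

The curve $f=0$ is then smooth at $A_i$, and both $y-t_i$ and
$x+\epsilon$ are local parameters there. Writing $x$ as a power series
in $y-t_i$ at each $A_i$, we find a polynomial $b$ such that $I_n$ is
the ideal of the divisor $n(A_1+A_2+A_3)$ on this curve, for all
$n\le72$. In particular,
\[
I_1=(x+\epsilon,\,P),\qquad I_6=((x+\epsilon)^6,\,g).
\]

Remove the common zeros of $p$ and $q$ other than the origin $O$. On
the rest of the curve, the function $(x+\epsilon)^6/q=-g/p$ has a zero
of order $6$ at each $A_i$ and a simple pole at $O$. It is a unit at
all other points. Since $\fa$ is the ideal of $12\,O$, we have
\begin{equation}\label{linkgen}
q^{12}I_{72}=(x+\epsilon)^{72}\fa
\end{equation}
on this part of the curve.

Now let $(g,0,\fa)$ be as in the statement. By Lemma
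\ref{irreducible}, it is the special point of an arc
$\operatorname{Spec}\C[[s]]\to\cX$ whose generic point is as above.
After a ramified base change, we may assume that $t_i\in s\C[[s]]$.
The ideals $I_1$ and $I_6$ tend to $(x,y^3)$ and $J$. The ideal
$I_{72}$ has a flat limit $I$, supported at $O$, and $f\in I\subset J$.

Regard the two sides of \eqref{linkgen} as ideals of
$\mathcal R=\C[[s,x,y]]/(f)$, using the flat extensions of $I_{72}$
and $\fa$. Neither $q$ nor $x$ is a zero divisor in
$\mathcal R/s\mathcal R$, so $\mathcal R/(q^{12})$ is flat over
$\C[[s]]$. The quotient $\mathcal R/q^{12}I_{72}$ is an extension of
$\mathcal R/(q^{12})$ by $\mathcal R/I_{72}$, so it is flat too. The
same argument applies to the right side. Two ideals with flat
quotients that agree after inverting $s$ are equal. Setting $s=0$
gives \eqref{link}.
\end{proof}

\subsubsection{\sf Counting parameters}
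Take $\fa=(f_3,f_4)$, where $f_3$ and $f_4$ have orders $3$ and $4$,
their leading forms are coprime, and the leading form of $f_3$ is not
divisible by $x$. Then $\fa$ has colength $12$, $\fm^6\subset\fa$ and
$\fa+(x)=(x,y^3)$. Hence $\fa\in\cZ$, and $\fa$ contains an element of
$G_0$.

Modulo $\fm^6$, the pairs $(f_3,f_4)$ depend on $15+11$ parameters.
Those giving the same $\fa$ depend on $9+8$ parameters. So these
ideals form a family of dimension $9$.

Since $x^6p\in\fa$, the condition $(g,0,\fa)\in\cX$ reads $qg\in\fa$.
It has a solution in $G_0$. Differences of elements of $G_0$ are
divisible by $x$, so the rank of this system on $G_0$ is at most
$\dim(xq,\fa)/\fa$. The algebra $\C[[x,y]]/(xq,\fm^4)$ has dimension
$7$, and the relation $f_3$ lowers this by at most one. Hence
$\dim(xq,\fa)/\fa\le12-6=6$. The solutions $g\in G_0$ thus form an
affine space of dimension at least $9$.

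Now let $p$ and $q$ vary too, in the space of polynomials of degree at
most $216$. Let $\rho$ be its dimension. The quadruples $(p,q,\fa,g)$
described above form a set of dimension at least
\[
2(\rho-1)+9+9=2\rho+16 .
\]
Consider the constructible set of tuples $(p,q,\fa,g,J,I)$ that
satisfy the conclusion of Lemma \ref{limit}. By that lemma, its
dimension is at least $2\rho+16$ as well.

We bound the fibers of its projection to $\Sigma_0$. The ideal $J$
determines $g$. The linear map $(p,q)\mapsto qg+x^6p\in J/I$ is
surjective, and $\dim J/I=216-18=198$. So the condition $f\in I$
leaves at most $2\rho-198$ parameters for $(p,q)$. Finally,
\eqref{link} determines $\fa$, because $f\in\fa$ and $x$ is not a zero
divisor modulo $f$. Therefore
\[
\dim\Sigma_0\ \ge\ (2\rho+16)-(2\rho-198)=214 .
\]
This proves Theorem \ref{excess}. \qed

\section{\sc The families $R_k$ and $S_{k,K,\tau}$}

\subsection{\bf Growth of even homology}
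Put $\kappa=30001$. All we need is that $\kappa$ is large and
$\kappa\equiv1\bmod3$.

\begin{proposition}\label{growth}
There is a constant $C$ with the following property. For every
$k\ge12$ there is $d$ with $2k\le d\le Ck$ such that the embedding
$M\mapsto z^{(\kappa-1)d/3}M$ induces a map
\[
H_\ev(Q_d(R_k))\to H_\ev(Q_{\kappa d}(R_k))
\]
of rank at least $k^{216}/C$.
\end{proposition}
\begin{proof}
The constants $C_1,C_2,\dots$ below do not depend on $k$.

\emph{A valuation.} Choose a discrete valuation $\nu$ of the function
field $\operatorname{Frac}\cA$ of $\cW$, with values in $\Z$, whose
center is the subvariety $\Sigma$ of Theorem \ref{excess}. Then
$\nu(t_i)\ge1$, and $\nu\ge0$ on $H[c_0,c_1,c_2]$. The element
$\beta=b(t_1)b(t_2)b(t_3)$ restricts to $c_0^3$ on $\Sigma$, so
$\nu(\beta)=0$.

Let $\nu_n\ge0$ be the order at $\nu$ of the section $\sigma$ pulled
back from $\Hilb^{3n}$. Note that $\nu_1=0$, and put
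$a=\nu_6+\nu_{72}$. By Lemma \ref{sections}, the minimum of $\nu$ on
$U_n$ is $-\nu_n$, and $\nu\ge-j\nu_n$ on $V_{n,j}$. By Corollary
\ref{trap}, $\nu\ge-(k+2)a$ on $\cM(R_k)$. So $\cM(R_k)$ maps to
\[
\cN=\{\phi\in\operatorname{Frac}\cA:\nu(\phi)\ge-(k+2)a\}\,\big/\,
\{\phi:\nu(\phi)>-ka\}.
\]
This $H$-module is killed by $\ft^{2a+1}$, and $\beta$ acts on it
invertibly.

\emph{Many elements.} The space $U_1U_6U_{72}$ is spanned by finitely
many forms in the $b_i$. By Lemma \ref{sections}(a), they define a map
to a projective space that is injective on $\Sigma$. So among them
there are forms $u_0,\dots,u_{217}$ of valuation $-a$ such that the
ratios $u_1/u_0,\dots,u_{217}/u_0$ are algebraically independent on
$\Sigma$.

The $\binom{k+217}{217}$ monomials of degree $k$ in these forms lie in
$\cM(R_k)$, by Corollary \ref{trap}. They are linearly independent in
$\cN$, and their degrees in the $b_i$ are at most $C_1k$. Hence, for
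some $d_0\le C_1k$, the image of $\cM_{d_0}(R_k)$ in $\cN$ has
dimension at least $k^{216}/C_2$.

The embedding $M\mapsto zM$ multiplies $\Phi$ by $\beta$, so
$\beta\cM_d\subset\cM_{d+3}$. We may therefore increase $d_0$ and
assume that $2k\le d_0\le C_3k$.

\emph{Many generators.} Put $d_i=\kappa^id_0$, and let $\cN_i$ be the
image of $\beta^{-(d_i-d_0)/3}\cM_{d_i}(R_k)$ in $\cN$. These are
$H$-submodules, and $\cN_0\subset\cN_1\subset\cdots$. Let $e_i$ be the
rank of the map $\cN_i\to\cN_{i+1}/\ft\cN_{i+1}$. Choose subspaces
$E_i\subset\cN_i$ of dimension $e_i$ with
$\cN_i\subset E_i+\ft\cN_{i+1}$. Iterating this inclusion gives
\[
\cN_0\ \subset\ E_0+\ft E_1+\dots+\ft^{2a}E_{2a}.
\]
Thus $\dim\cN_0\le\dim(H/\ft^{2a+1})\,(e_0+\dots+e_{2a})$. It follows
that $e_i\ge k^{216}/C_4$ for some $i\le2a$.

Take $d=d_i$. By \eqref{forget}, $\Phi$ induces a surjection from
$W(Q_{\kappa d}(R_k))$ onto $\cN_{i+1}/\ft\cN_{i+1}$. It carries the
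image of $W(Q_d(R_k))$ onto the image of $\cN_i$. So the map in the
statement has rank at least $e_i$.
\end{proof}

\subsection{\bf Proof of the Main Theorem}

\subsubsection{\sf Raising the rank}\label{sec:raise}
Let $R$ be any branch, and let $\C^*$ scale the last coordinate of
$\cO^{r+1}$. The modules $M\oplus\cO$ form an open and closed subset
of the fixed locus of $\cJ_{R,r+1}[e+\delta]$, isomorphic to
$\cJ_{R,r}[e]$.

If a $\C^*$-variety has no odd homology, then it has no odd
equivariant homology. By localization, its fixed locus has no odd
homology either. So odd homology in rank $r$ forces odd homology in
all higher ranks. It remains to treat $r=3$ in (i) and $r=1$ in (ii).

\subsubsection{\sf Part (i)}
Let $R=R_k$, and suppose that no $\cJ_{R,3}[e]$ has odd homology. Take
$d$ from Proposition \ref{growth}, and stratify $Q_d(R)$ according to
the module $\cO M$.

The $\cO$-submodules of $\cO^3$ of colength $j$ form $\binom{j+2}{2}$
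affine cells, given by Hermite normal forms. Over such a cell, the
stratum of $Q_d(R)$ is the product of the cell and
$\cJ_{R,3}[3\delta-d+j]$. By our assumption,
\[
h_\ev(Q_d(R))\ \le\ \binom{d+2}{2}\sum_e\chi(\cJ_{R,3}[e])
\ =\ \binom{d+2}{2}\,\chi(\Jb_R)^3 .
\]
The equality follows by passing to $T$-fixed points, which are direct
sums of three standard modules of rank one.

By Lemma \ref{euler}, $\chi(\Jb_R)=O(k^{71})$. So the right side is
$O(k^{215})$. For large $k$, this contradicts Proposition
\ref{growth}. \qed

\subsubsection{\sf Part (ii)}
Take $d$ from Proposition \ref{growth} and put $K=72d$. Identify
$\Lambda$ with $\C[[\zeta]]$ by means of the $\cO$-basis
$1,\zeta,\zeta^2$. Let $\cY\to\mathbb A^1$ be the projective family
whose fiber $\cY_\tau$ consists of the $\C[[\xi_k]]$-submodules of
$\Lambda$ of colength $\kappa d$ that are stable under
$\theta_k+\tau z^K\zeta$. Then $\cY_0=Q_{\kappa d}(R_k)$.

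Let $\tau\ne0$ and $S=S_{k,K,\tau}$. The formula for the conductor in
terms of the characteristic exponents gives
$2\delta(S)\le215(3K+1)-215$. So $\delta(S)\le323K\le\kappa d$, and
therefore $\cY_\tau=\Jb_S$.

Every $M\in Q_d(R_k)$ contains $\xi_k^d\Lambda=z^K\Lambda$. Hence $M$
and $z^{(\kappa-1)d/3}M$ are stable under $z^K\zeta$. So the embedding
of Proposition \ref{growth} extends to an embedding of
$Q_d(R_k)\times\mathbb A^1$ into $\cY$.

Over a small disc around $0$, the family $\cY$ retracts onto $\cY_0$.
Thus, for small $\tau\ne0$, the map of Proposition \ref{growth}
factors as
\[
H_\ev(Q_d(R_k))\to H_\ev(\cY_\tau)\to H_\ev(\cY_0).
\]
It follows that $h_\ev(\cY_\tau)\ge k^{216}/C$. The Betti numbers of
$\cY_\tau$ are constant outside a finite set of $\tau$, so this bound
holds for all but finitely many $\tau\in\Z$.

On the other hand, $K=O(k)$, so $\chi(\Jb_S)=O(k^{215})$ by Lemma
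\ref{euler}. Since $h_\odd=h_\ev-\chi$, both inequalities in (ii) hold
for large $k$, after enlarging $C$.

Finally, $\Jb_S$ is filtered by closed subsets whose successive
differences are the $\cJ_{S,1}[e]$. So one of these has odd homology.
\qed

\subsubsection{\sf Proof of Corollary \ref{cor}}
A variety with an affine paving has no odd homology. The point count
of $\Jb_S$ is polynomial \cite{KT}, so its weight polynomial involves
only even weights. If the cohomology were pure, there would be no
cancellation in this polynomial, and the odd cohomology would vanish.
The same argument applies to the reductions of $S$ modulo almost all
primes.

The motivic superpolynomial is a polynomial in $q,t,a$ by \cite{Ob2}.
Its value at $q=t=1$, $a=0$ is $\sum_e\chi(\cJ_{S,r}[e])$. The value
of the singular superpolynomial there is $\sum_eh_\ev(\cJ_{S,r}[e])$,
which is strictly larger by Theorem \ref{main}(ii). \qed

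\medskip
{\sf What remains open.}
Our argument does not give an explicit value of $k$, and we do not
claim that the multiplicities $72$ and $216$ are minimal. It does not
decide whether two characteristic pairs suffice in ranks one and two.
Our affine Springer fibers are ramified, so the purity hypothesis for
unramified elements is not addressed here. Neither is the positivity
of the coefficients of the DAHA superpolynomials: the extra even
classes and the odd ones cancel in the point count.

\end{document}
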